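\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem 3}
\newtheorem*{corA}{Corollary 1}
\newtheorem*{corB}{Corollary 2}
\newtheorem*{corC}{Corollary 3}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Mt}{\widetilde M}
\newcommand{\ca}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cp}{\mathcal P}
\newcommand{\gf}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\Hom}{\operatorname{H}}
\newcommand{\htop}{h_{\operatorname{top}}}

\begin{document}

\title[Positive entropy on almost every energy level]{Positive topological entropy on almost every energy level in cotangent bundles}
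\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed energy hyperbolic manifold. Macarini and Schlenk proved that the flow on a fiberwise starshaped hypersurface in $T^*M$ has positive topological entropy. We consider instead an arbitrary smooth function $H\colon T^*M\to\RR$ that tends to $+\infty$ at infinity. Let $h(E)$ be the topological entropy of its flow on the level $E$, and let $c_u(H)$ be Ma\~n\'e's critical value of the universal cover.

\medskip\noindent
{\bf Theorem 1.} {\it $h(E)>0$ for almost every $E>c_u(H)$, and $1/h$ is locally integrable on $(c_u(H),\infty)$.}

\medskip\noindent
The following consequence answers a question of Macarini and Schlenk.

\medskip\noindent
{\bf Corollary 1.} {\it The flow on a stable hypersurface enclosing the zero section has positive topological entropy. This applies to hypersurfaces of contact type.}

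\medskip\noindent
An example shows that ``almost every'' cannot be replaced by ``every'', even for regular levels that meet each ray exactly once. We also enlarge the class of base manifolds.

\medskip\noindent
{\bf Theorem 2.} {\it If $\pi_1(M)$ has polynomial growth and the universal cover has infinite dimensional homology over some field, then $M$ is energy hyperbolic.}

\medskip\noindent
This proves the conjecture of Paternain and Petean on manifolds with a geodesic flow of zero entropy, unless $\pi_1(M)$ has intermediate growth.
\end{abstract}

\maketitle

\section{Introduction and main results}

On many closed manifolds $M$, the topology of the loop space forces every geodesic flow to have positive topological entropy. This is due to Dinaburg, Gromov, Paternain and Paternain--Petean, see \cite{Pa,PP}. Macarini and Schlenk \cite{MS} extended it to hypersurfaces in $T^*M$ that are {\it fiberwise starshaped}, meaning that they bound a neighborhood of the zero section and are transverse to the radial vector field. We determine what remains true when this geometric hypothesis is dropped. We first describe the base manifolds and the range of energies. All manifolds and functions are $C^\infty$-smooth.

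\subsection{Energy hyperbolic manifolds}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d$, and fix $q_0\in M$. Let $\Omega$ be the space of $W^{1,2}$-loops $q\colon[0,1]\to M$ based at $q_0$, and let $\ce^c\subset\Omega$ be the set where $\frac12\int_0^1|\dot q|^2dt\le c$. For a field $\FF$ put
\[
\beta_\FF(\ell)=\operatorname{rank}\bigl(\Hom_*(\ce^{\ell^2/2};\FF)\to \Hom_*(\Omega;\FF)\bigr),
\qquad
C(M,g)=\sup_\FF\,\liminf_{\ell\to\infty}\frac1\ell\log\beta_\FF(\ell),
\]
where $\FF$ runs over the prime fields. As in \cite{FS1,MS}, we call $M$ {\it energy hyperbolic} if $C(M,g)>0$. This condition is independent of $g$ and $q_0$.

\medskip\noindent
{\bf Examples.} By \cite[Propositions 1.8 and 1.11]{FS1}, $M$ is energy hyperbolic in the following two cases.

{\bf 1.} The group $\pi_1(M)$ has exponential growth.

{\bf 2.} There is a map $K\to M$ from a finite simply connected CW complex such that, over some prime field, the rank of the induced map on loop space homology in degrees $\le n$ grows exponentially with $n$.

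\subsection{Energy levels and the critical value}

Let $H\colon T^*M\to\RR$ be a function that tends to $+\infty$ at infinity. We assume neither convexity nor any growth condition. The equations $\dot q=\pp_pH$, $\dot p=-\pp_qH$ define a flow $\gf_H^t$ that preserves the compact sets $\Sigma_E=H^{-1}(E)$. Put
\[
h(E)=\htop\bigl(\gf_H^t|_{\Sigma_E}\bigr),
\]
with $h(E)=0$ if $\Sigma_E$ is empty. Let $\Mt$ be the universal cover of $M$. We use the same symbol for a function on $T^*M$ and for its lift to $T^*\Mt$. Define
\[
c_u(H)=\inf_{u\in C^\infty(\Mt)}\ \sup_{\tilde q\in\Mt}H\bigl(\tilde q,du(\tilde q)\bigr).
\]
For convex superlinear $H$ this is Ma\~n\'e's critical value of the universal cover \cite{CIPP}. Taking $u=0$ shows that $c_u(H)$ is at most the maximum of $H$ on the zero section.

\subsection{Main result}

\begin{thmA}
Let $M$ be energy hyperbolic, and let $H\colon T^*M\to\RR$ tend to $+\infty$ at infinity. Then $h(E)>0$ for almost every $E>c_u(H)$.

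More precisely, let $a<b$, $u\in C^\infty(\Mt)$ and $R>0$ be such that $H\le a$ on the graph of $du$, and $|p-du(\tilde q)|\le R$ whenever $H(\tilde q,p)\le b$. Then
\begin{equation}\label{e:main}
\int_a^b\frac{dE}{h(E)}\,\le\,\frac{R}{C(M,g)}.
\end{equation}
\end{thmA}

\noindent
{\bf Discussion.}
{\bf 1.} The constant in \eqref{e:main} is optimal. For $H=\frac12|p|^2$, $u=0$, $a=0$ and $R=\sqrt{2b}$, the inequality says that the entropy of the unit speed geodesic flow is at least $C(M,g)$. In constant curvature $-1$ both numbers equal $d-1$.

\smallskip
{\bf 2.} The threshold $c_u(H)$ cannot be lowered in general. The magnetic Hamiltonian in \cite[Section 7]{MS} equals $\frac12$ on the zero section and has $h(E)=0$ for all $E\le\frac12$.

\smallskip
{\bf 3.} The exceptional energies can form a Cantor set, and $h^{-r}$ need not be locally integrable for any $r>1$. This is Theorem 3 below.

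\smallskip
{\bf 4.} For convex $H$ one can use the Lagrangian action, see \cite{CIPP,BuP}. Without convexity, the extensions of \cite{MS} known to us all start from a contact manifold. They concern positive contact isotopies \cite{Da}, bounds in terms of volume \cite{AASS}, and boundaries of Liouville domains with large wrapped Floer homology or positive barcode entropy \cite{AM,FLS,Fe,Ahn}. In Theorem 1 no level needs to be of contact type.

\subsection{Stable hypersurfaces and closed orbits}

A closed hypersurface $\Sigma\subset T^*M$ is {\it stable} \cite{HZ} if it has a tubular neighborhood $(s,x)\mapsto\psi_s(x)$, $|s|<1$, $x\in\Sigma$, such that $\psi_0$ is the inclusion and each $\psi_s$ maps the characteristics of $\Sigma$ to those of $\psi_s(\Sigma)$. A hypersurface of contact type is stable: use the flow of a transverse Liouville vector field. The characteristic flow on $\Sigma$ is defined up to a time change. Since it has no fixed points, the positivity of its entropy does not depend on this choice, see \cite[p.~113]{KH}.

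\begin{corA}
Let $M$ be energy hyperbolic, and let $U\subset T^*M$ be a compact domain whose boundary $\Sigma$ is smooth and stable. Assume that $U$ contains the zero section or, more generally, that the lift of $U$ to $T^*\Mt$ contains the graph of an exact $1$-form. Then the characteristic flow on $\Sigma$ has positive topological entropy.
\end{corA}

For fiberwise starshaped $\Sigma$ this is Theorem 1 of \cite{MS}. For $\Sigma$ of restricted contact type it gives a positive answer to \cite[Question 1.1]{MS}. One difficulty in that question is that the sets $\Sigma\cap T_q^*M$ need not be Legendrian. Counting closed orbits avoids this difficulty, and we expect that \cite{FLS} and Viterbo's transfer map give the restricted contact type case when the homology of the {\it free} loop space grows exponentially. That route requires a different hypothesis on $M$ and a Liouville form on all of $U$.

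Over surfaces, positive entropy produces closed orbits.

\begin{corB}
Let $M$ be a closed surface of negative Euler characteristic, and let $H$ be as in Theorem 1. For almost every $E>c_u(H)$, the number of geometrically distinct closed orbits on $\Sigma_E$ of period at most $T$ grows exponentially with $T$. The same holds on every hypersurface as in Corollary 1.
\end{corB}

\subsection{More energy hyperbolic manifolds}

\begin{thmB}
Assume that $\pi_1(M)$ has polynomial growth and that $\Hom_*(\Mt;\FF)$ is infinite dimensional for some field $\FF$. Then $M$ is energy hyperbolic.
\end{thmB}

For manifolds of this kind, Frauenfelder and Schlenk \cite{FS2} obtained the lower bound $e^{\sqrt T}$ for the number of chords of length at most $T$. We use their products of primitive classes, and obtain exponential growth from a better estimate of their length.

Recall that a finite simply connected complex is {\it elliptic} if its total rational homotopy is finite dimensional.

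\begin{corC}
Assume that $\pi_1(M)$ has polynomial or exponential growth. Then $M$ is energy hyperbolic, so that Theorem 1 and Corollary 1 apply, in each of the following cases.
\begin{itemize}
\item[(i)] $\Mt$ does not have the rational homotopy type of a finite elliptic complex.
\item[(ii)] $\pi_1(M)$ is infinite and $\chi(M)\ne0$.
\end{itemize}
\end{corC}

Paternain and Petean \cite{PP} conjectured that if $M$ has a geodesic flow of zero entropy, then $\Mt$ has the rational homotopy type of a finite elliptic complex. They proved this in dimensions $4$ and $5$. Corollary 3 proves it in all dimensions, and for all Reeb flows on the spherization, provided that $\pi_1(M)$ does not have intermediate growth. We are unable to treat that remaining case. We know of no finitely presented group of intermediate growth.

\subsection{Exceptional levels}

One might hope that every closed hypersurface enclosing the zero section has positive entropy. This is false, even for smooth limits of fiberwise starshaped hypersurfaces.

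\begin{thmC}
There are an energy hyperbolic $3$-manifold $M$ and a function $H\colon T^*M\to[0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] $H$ vanishes on the zero section, has no other critical points, and increases strictly to $+\infty$ along every ray in every fiber. In particular, $c_u(H)=0$.
\item[(ii)] There is a Cantor set in $(0,\infty)$ on which $h$ vanishes. For all other $E>0$ the level $\Sigma_E$ is fiberwise starshaped.
\item[(iii)] For no $r>1$ is $h^{-r}$ locally integrable on $(0,\infty)$.
\end{itemize}
\end{thmC}

\begin{question}
{\rm Do such examples exist over a surface of negative Euler characteristic?}
\end{question}

Section~\ref{s:idea} outlines the proof of Theorem 1. Section~\ref{s:ham} introduces a family of Hamiltonians and counts their chords, and Section~\ref{s:minimax} constructs minimax values for this family. Theorem 1 is proved in Section~\ref{s:th1}, Corollaries 1 and 2 in Section~\ref{s:cor}, and Theorem 2 and Corollary 3 in Section~\ref{s:th2}. The example of Theorem 3 is given in Section~\ref{s:example}.

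\section{Idea of the proof}\label{s:idea}

Loops of length at most $\ell$ carry $N\approx e^{C(M,g)\ell}$ independent homology classes. These classes yield $N$ orbits between two fibers of $T^*M$, near any energy $s\in[a,b]$, whose actions $c_1(s),\dots,c_N(s)$ lie roughly between $0$ and $R\ell$. On a fiberwise starshaped level the action of an orbit controls its duration. On a general level it does not. However, the duration is the derivative of the action with respect to the energy. This is the basis of Struwe's argument for the almost existence of closed orbits \cite{St}. We apply it to the average $\frac1N\sum_jc_j(s)$.

By Yomdin's theorem there are, on average over the end point and over nearby energies, at most about $e^{h(s)T}$ orbits of duration at most $T$. Hence most of our $N$ orbits last at least $(\log N)/h(s)$, and the derivative of the average action is at least about $C(M,g)\ell/h(s)$. Integration from $a$ to $b$ gives \eqref{e:main}.

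In place of the Floer homology used in \cite{FS1,MS}, we work with broken orbits in the manner of Chaperon \cite{Ch} and Laudenbach--Sikorav \cite{LS}, and with minimax values as in Viterbo \cite{Vi}. In this model the function $u$ on the universal cover gives a lower bound for the action directly.

\section{Relevant Hamiltonians and their action spectra}\label{s:ham}

In Sections~\ref{s:ham} to \ref{s:th1} we fix $H,a,b,u,R$ as in Theorem 1 and a lift $\tilde q_0\in\Mt$ of $q_0$. We fix $\gamma\in(0,C(M,g))$ and a prime field $\FF$ with $\beta_\FF(\ell)\ge e^{\gamma\ell}$ for all large $\ell$. Homology has coefficients in $\FF$. Let $D$ be the diameter of $M$, and let $\pi\colon T^*M\to M$ be the projection. Choose $\delta\in(0,\frac{b-a}3)$ and $R_1>0$, and define $I$, so that
\[
I=[a,b-2\delta],\qquad \{H\le b+1\}\subset\{|p|<R_1\}.
\]
Note that $|du|<R_1$. The remaining choices depend on a large number $\ell$. Put $N=\lceil e^{\gamma\ell}\rceil$.

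\subsection{A compact family of paths}

\begin{lemma}\label{l:paths}
There is $V_0>0$ with the following property. For every $q\in M$ there is a compact set $P_q$ of piecewise smooth paths $[0,1]\to M$ from $q_0$ to $q$, of length at most $\ell+D$ and speed at most $V_0$, whose inclusion into the space of all continuous paths from $q_0$ to $q$ has rank at least $N$ in homology.
\end{lemma}

\begin{proof}
Choose $n$ such that $\ell/\sqrt n$ is less than the injectivity radius. Then $\ce^{\ell^2/2}$ deforms onto its compact subset of loops that are geodesic on each interval $[\frac{j-1}n,\frac jn]$, see \cite[\S16]{Mi}. These loops have length at most $\ell$ and speed at most $\ell\sqrt n$. Concatenation with a minimal geodesic from $q_0$ to $q$ is a homotopy equivalence of path spaces. So we may take $V_0=2\max(\ell\sqrt n,D)$.
\end{proof}

\subsection{The Hamiltonians $K_s$}

Let $H_1=\theta\circ H$, where $\theta$ is nondecreasing, $\theta(E)=E$ for $E\le b$, and $\theta$ is constant on $[b+1,\infty)$. Then $H_1$ is constant near $\{|p|\ge R_1\}$. Choose $L$, and then $V$, such that
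\begin{equation}\label{e:LV}
L\delta>\max\bigl\{V_0(2R_1+1),\,\gamma\ell\bigr\},\qquad V>\max\bigl\{V_0,\,L\max|\pp_pH_1|\bigr\}.
\end{equation}
Choose a function $k\colon\RR\to[0,\infty)$ with
\[
k=0\text{ on }(-\infty,0],\qquad k''>0\text{ on }(0,\delta),\qquad k'=L\text{ on }[\delta,\infty),
\]
and let $\eta\colon(0,L)\to(0,\delta)$ be the inverse of $k'|_{(0,\delta)}$. Choose $G\colon[0,\infty)\to[0,\infty)$ with
\[
G=0\text{ on }[0,R_1],\quad 0\le G'<V,\quad G'\ge V_0\text{ on }[R_1+1,\infty),\quad G'(r)=V-\tfrac1r\text{ for large }r .
\]
For large $r$ we have $rG'(r)-G(r)=\log r+\text{const}$, so
\begin{equation}\label{e:G}
rG'(r)-G(r)\to\infty\quad\text{as }r\to\infty.
\end{equation}
For $s\in I$ define
\[
K_s=k(H_1-s)+G(|p|).
\]

\begin{lemma}\label{l:K}
For all $s\in I$ the following hold.
\begin{itemize}
\item[(i)] $|\pp_pK_s|<V$.
\item[(ii)] $K_s=0$ on the graph of $du$.
\item[(iii)] $\langle p-du(\tilde q),v\rangle-K_s(\tilde q,p)\le R|v|$ for all $(\tilde q,p)\in T^*\Mt$ and $v\in T_{\tilde q}\Mt$ with $|v|\le V_0$.
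\end{itemize}
\end{lemma}

\begin{proof}
The differentials of the two summands of $K_s$ have disjoint supports, which gives (i). On the graph of $du$ we have $H\le a\le s$ and $|p|<R_1$, which gives (ii). Where $H\le b$, assertion (iii) follows from $K_s\ge0$ and the definition of $R$. Where $H>b$ we have $H_1-s\ge2\delta$, and so
\[
K_s\,\ge\,L\delta+V_0(|p|-R_1-1)\,\ge\,V_0(|p|+R_1)\,\ge\,\langle p-du,v\rangle.\qedhere
\]
\end{proof}

\subsection{Chords and their actions}

Let $\cp(s,q)$ be the set of orbits $x\colon[0,1]\to T^*M$ of $K_s$ with $x(0)\in T^*_{q_0}M$ and $x(1)\in T_q^*M$. We call them {\it chords}. If the lift of $\pi\circ x$ starting at $\tilde q_0$ ends at $\tilde q$, we put
\[
\ca_s(x)=\int_x p\,dq-\int_0^1K_s(x(t))\,dt-\bigl(u(\tilde q)-u(\tilde q_0)\bigr).
\]
The function $H_1$ is constant along $x$. We define the {\it duration} of $x$ by
\[
T(x)=k'\bigl(H_1(x)-s\bigr)\in[0,L].
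\]
If $T(x)<L$, then $H_1(x)<s+\delta<b$, so $K_s=k(H-s)$ near $x$. If in addition $q\ne q_0$, then $x$ is not constant, and we find
\begin{equation}\label{e:short}
T(x)>0,\qquad H(x)=s+\eta(T(x)),\qquad x(t)=\gf_H^{tT(x)}(x(0)).
\end{equation}

Call $(s,q)$ {\it regular} if $q$ is a regular value of $\pi\circ\gf^1_{K_s}\colon T^*_{q_0}M\to M$. The other pairs form a $\sigma$-compact set, which has measure zero by the theorems of Sard and Fubini.

\begin{lemma}\label{l:branches}
Let $(s_0,q)$ be regular and let $B\in\RR$. For $s$ near $s_0$ there are finitely many pairwise distinct chords $x_i(s)\in\cp(s,q)$, depending smoothly on $s$, which include all chords in $\cp(s,q)$ of action at most $B$. They satisfy
\[
\frac d{ds}\ca_s(x_i(s))=T(x_i(s)).
\]
\end{lemma}

\begin{proof}
A chord starting at $|p|=r\ge R_1$ projects to a geodesic of length less than $V$. Its action differs from $rG'(r)-G(r)$ by an amount bounded independently of $r$ and $s$. By \eqref{e:G}, the chords of action at most $B$ therefore start in a compact subset of $T^*_{q_0}M$ that does not depend on $s$. The first claim now follows from the implicit function theorem. Since chords are critical points of the action, the derivative in question is $-\int_0^1(\pp_sK_s)(x_i(s)(t))\,dt=T(x_i(s))$.
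\end{proof}

\subsection{Chords of short duration are rare}

We use the following results on a $C^\infty$-flow $\phi^t$ on a closed manifold.

\begin{itemize}
\item[(B)] If $F$ is a continuous first integral, then $\htop(\phi^t)$ is the supremum of the entropies on the level sets of $F$ (Bowen \cite[Corollary 18]{Bo}).
\item[(Y)] For every compact submanifold $Y$, possibly with boundary, we have \linebreak $\limsup_{t\to\infty}\frac1t\log\operatorname{vol}(\phi^t(Y))\le\htop(\phi^t)$ (Yomdin \cite{Y}).
\item[(N)] The metric entropy of $\phi^1$ is an upper semicontinuous function on the space of invariant probability measures (Newhouse \cite{Ne}).
\end{itemize}
We apply them to the flow of $\rho\circ H$, where $\rho'$ has compact support. This flow is trivial outside a compact set, and so it extends to the double of a large disc bundle. Its entropy on $\Sigma_E$ is $|\rho'(E)|\,h(E)$.

\begin{lemma}\label{l:usc}
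The function $h$ is upper semicontinuous.
\end{lemma}

\begin{proof}
Let $E_n\to E$, where we may assume that the $\Sigma_{E_n}$ are nonempty, and take $\rho'=1$ near $E$. By the variational principle, $\Sigma_{E_n}$ carries an invariant measure of entropy at least $h(E_n)-\frac1n$. Every weak limit of these measures is supported on $\Sigma_E$. Now apply (N) and the variational principle.
\end{proof}

Let $n_T(s,q)$ be the number of chords $x\in\cp(s,q)$ with $T(x)\le T$.

\begin{proposition}\label{p:count}
Let $J=[s',s'']\subset I$, and let $\kappa$ be larger than the maximum of $h$ on $[s'-\delta,s''+2\delta]$. There is a constant $C$, independent of $\ell$, such that
\[
\int_M\int_Jn_T(s,q)\,ds\,dq\,\le\,C(1+T)\,e^{\kappa T}\qquad\text{for all }T\in(0,L).
\]
\end{proposition}

\begin{proof}
Let $Y=T^*_{q_0}M\cap H^{-1}([s',s''+\delta])$. Denote by $j_t(y)$ the $d$-dimensional Jacobian of $\gf_H^t|_{T^*_{q_0}M}$ at $y$, with respect to a fixed metric on $T^*M$. Choose $\rho$ such that $0\le\rho'\le1$, $\rho'=1$ near $[s',s''+\delta]$, and $\rho'$ is supported in $(s'-\delta,s''+2\delta)$. By (B), the flow of $\rho\circ H$ has entropy less than $\kappa$. It agrees with $\gf_H^t$ near $Y$. Applying (Y) to a disc in $T^*_{q_0}M$ that contains $Y$, we get
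\begin{equation}\label{e:yomdin}
\int_Yj_t(y)\,dy\le C_1e^{\kappa t}\qquad\text{for all }t\ge0,
\end{equation}
with $C_1$ independent of $\ell$. Consider the map
\[
\Phi\colon Y\times(0,T]\to\RR\times M,\qquad \Phi(y,t)=\bigl(H(y)-\eta(t),\,\pi(\gf_H^t(y))\bigr).
\]
By \eqref{e:short}, $n_T(s,q)=\#\Phi^{-1}(s,q)$ for $s\in J$ and $q\ne q_0$.

For fixed $t$, the map $\Phi$ is the composition of $\gf_H^t$ with $(H-\eta(t),\pi)$. The differential of the latter map is bounded on $\{H\le b\}$, independently of $t$ and $\ell$. Moreover, $|\pp_t\Phi|\le\eta'(t)+\max_{\{H\le b\}}|\pp_pH|$. Hence the Jacobian of $\Phi$ is at most $C_2(1+\eta'(t))j_t(y)$, with $C_2$ independent of $\ell$. By the area formula and \eqref{e:yomdin}, the integral to be estimated is at most
\[
C_1C_2\,e^{\kappa T}\int_0^T(1+\eta'(t))\,dt\,\le\,C_1C_2(T+\delta)\,e^{\kappa T}.\qedhere
\]
\end{proof}

\section{Minimax values of a discrete action functional}\label{s:minimax}

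In this section $\ell$ is fixed, and constants may depend on it. Let $m$ be a large integer and put $\tau=1/m$. We assume in particular that $2\tau V$ is less than the injectivity radius.

\subsection{A generating function for one step}

The next lemma is a version of the construction in \cite{LS}.

\begin{lemma}\label{l:step}
For large $m$ there are functions $W_s\colon T^*M\to\RR$, depending smoothly on $s\in I$, with the following properties.
\begin{itemize}
\item[(i)] $W_s=\tau K_s$ on $\{|p|\ge R_1\}$. Everywhere, $|\pp_pW_s|<\tau V$ and $|W_s-\tau K_s|\le C\tau^2$, with $C$ independent of $s$ and $m$.
\item[(ii)] For $\operatorname{dist}(q,q')<\tau V$ and $p\in T_q^*M$ put
\[
\sigma_s(q,q',p)=\langle p,\exp_q^{-1}q'\rangle-W_s(q,p).
\]
The set $\{\pp_p\sigma_s=0\}$ is cut out transversely, and the map
\[
(q,q',p)\mapsto\bigl((q,-\pp_q\sigma_s),(q',\pp_{q'}\sigma_s)\bigr)
\]
is a diffeomorphism from this set onto the graph of $\gf^\tau_{K_s}$. On this set, $\sigma_s$ equals the integral of $p\,dq-K_s\,dt$ over the corresponding orbit segment.
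\end{itemize}
\end{lemma}

\begin{proof}
For $y=(q,p_0)$ write $\gf^\tau_{K_s}(y)=(q',p')$ and $v(y)=\exp_q^{-1}q'$. By Lemma~\ref{l:K}\,(i), $|v(y)|<\tau V$. Let $w(y)$ be the integral of $p\,dq-K_s\,dt$ over the orbit segment from $y$ to $(q',p')$. The first variation formula gives $dw=p'dq'-p_0\,dq$. Define a fiber preserving map
\[
\Theta(y)=(q,p),\qquad p=p'\circ d_{v(y)}\exp_q .
\]
On $\{|p_0|\ge R_1\}$ the flow is a reparametrized geodesic flow, so $\Theta$ is the identity there by the Gauss lemma. Moreover, $\Theta$ depends smoothly on $(\tau,s)$ and is the identity for $\tau=0$. Hence it is a diffeomorphism for small $\tau$. Define $W_s$ by
\[
W_s(\Theta(y))=\langle p,v(y)\rangle-w(y).
\]
Along a fiber we have $dw=p'dq'=\langle p,dv\rangle$. Therefore
\begin{equation}\label{e:dW}
\pp_pW_s(\Theta(y))=v(y).
\end{equation}
On $\{|p_0|\le R_1\}$ we have
\[
v=\tau\pp_pK_s(y)+O(\tau^2),\quad p=p_0+O(\tau),\quad w=\tau\bigl(\langle p_0,\pp_pK_s(y)\rangle-K_s(y)\bigr)+O(\tau^2).
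\]
On $\{|p_0|\ge R_1\}$ these identities hold without error terms. Together with \eqref{e:dW} this proves (i).

The derivative of $\pp_p\sigma_s=\exp_q^{-1}q'-\pp_pW_s$ with respect to $q'$ is invertible, which gives transversality. By \eqref{e:dW}, the zero set is parametrized by $y$. On this set $\sigma_s=w$, and $\pp_{q'}\sigma_s=p'$ by the definition of $p$. Differentiating $\sigma_s=w$ along the zero set gives $(\pp_q\sigma_s+p_0)\,dq=0$. Since $y\mapsto q$ is a submersion, $\pp_q\sigma_s=-p_0$.
\end{proof}

\subsection{The functional $S_s$}

Fix $q\in M$ and put $q_m=q$. Let
\[
\Lambda=\bigl\{(q_1,\dots,q_{m-1})\in M^{m-1}\mid\operatorname{dist}(q_{i-1},q_i)<\tau V\text{ for }i=1,\dots,m\bigr\}.
\]
We view its points as broken geodesics from $q_0$ to $q$, and write $v_i=\exp_{q_{i-1}}^{-1}q_i$. Let $X\to\Lambda$ be the vector bundle whose fiber consists of the tuples $(p_1,\dots,p_m)$ with $p_i\in T^*_{q_{i-1}}M$. Parallel transport from $q_0$ along the broken geodesic gives an isometric trivialization $X\cong\Lambda\times\RR^{dm}$.

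Lifting the broken geodesic gives points $\tilde q_0,\dots,\tilde q_m\in\Mt$. Put $z_i=du(\tilde q_{i-1})\in T^*_{q_{i-1}}M$ and $\Delta=u(\tilde q_m)-u(\tilde q_0)$. The function $\Delta$ is bounded and locally constant on $\Lambda$. Define
\[
S_s\colon X\to\RR,\qquad S_s=\sum_{i=1}^m\sigma_s(q_{i-1},q_i,p_i)-\Delta .
\]
The lifted paths stay in the ball of radius $V$ around $\tilde q_0$, on which the Hessian of $u$ is bounded. Hence $\Delta=\sum_i\langle z_i,v_i\rangle+O(m\tau^2)$. In view of Lemma~\ref{l:step}\,(i) we can therefore fix $m$ so large that on all of $X$, and for all $s\in I$,
\begin{equation}\label{e:approx}
\Bigl|\,S_s-\sum_{i=1}^m\bigl(\langle p_i-z_i,v_i\rangle-\tau K_s(q_{i-1},p_i)\bigr)\Bigr|\le1 .
\end{equation}

\begin{lemma}\label{l:morse}
The critical points of $S_s$ correspond bijectively to the chords $x\in\cp(s,q)$, and the critical values are the actions $\ca_s(x)$. If $(s,q)$ is regular, then $S_s$ is a Morse function. There is a complete metric on $X$ for which $S_s$ satisfies the Palais--Smale condition.
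\end{lemma}

\begin{proof}
By Lemma~\ref{l:step}\,(ii), the equations $\pp_{p_i}S_s=0$ describe $m$ orbit segments, and the equations $\pp_{q_i}S_s=0$ say that consecutive segments fit together. This gives the first claim. We linearize these equations and use the transversality in Lemma~\ref{l:step}\,(ii). The kernel of the Hessian is then identified with the space of vertical vectors at $x(0)$ whose image under $d\gf^1_{K_s}$ is vertical. This gives the second claim.

Equip $X\cong\Lambda\times\RR^{dm}$ with the product of a complete metric on $\Lambda$ and the complete metric $\sum_i|dp_i|^2/(1+|p_i|^2)$. Consider a sequence along which $S_s$ is bounded and $|dS_s|\to0$. Then $(1+|p_i|)\,|\pp_{p_i}S_s|\to0$ for each $i$. We have
\[
S_s+\Delta=\sum_i\langle p_i,\pp_{p_i}S_s\rangle+\sum_i\bigl(\langle p_i,\pp_pW_s\rangle-W_s\bigr)(q_{i-1},p_i).
\]
By Lemma~\ref{l:step}\,(i) and \eqref{e:G}, each term of the last sum is bounded below and tends to $+\infty$ as $|p_i|\to\infty$. So the $p_i$ stay bounded. On the resulting compact subset of $T^*M$, the norm $|\pp_pW_s|$ is bounded by a constant less than $\tau V$. Since $v_i-\pp_pW_s(q_{i-1},p_i)\to0$, the base points eventually stay in a compact subset of $\Lambda$. Hence a subsequence converges.
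\end{proof}

\subsection{Minimax values}

Let $Z\subset X$ be the section $\{p_i=z_i\text{ for all }i\}$. By \eqref{e:approx} and Lemma~\ref{l:K}\,(ii),
\begin{equation}\label{e:Z}
S_s\ge-1\quad\text{on }Z .
\end{equation}
So the set $X^-=\bigcap_{s\in I}\{S_s<-2\}$ is disjoint from $Z$. For $c\ge-2$ and $j=1,\dots,N$ define
\begin{align*}
\nu_s(c)&=\operatorname{rank}\bigl(\Hom_*(\{S_s<c\},X^-)\to\Hom_*(X,X\setminus Z)\bigr),\\
c_j(s)&=\inf\{c\ge-2\mid\nu_s(c)\ge j\}.
\end{align*}

\begin{proposition}\label{p:minimax}
\begin{itemize}
\item[(i)] $-1\le c_j(s)\le R(\ell+D)+1$.
\item[(ii)] The functions $c_j$ are Lipschitz on $I$.
\item[(iii)] If $(s,q)$ is regular, then there are $N$ distinct chords in $\cp(s,q)$ with actions $c_1(s),\dots,c_N(s)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \eqref{e:Z}, $\nu_s(c)=0$ for $c\le-1$. This is the lower bound.

Evaluating the paths in $P_q$ at the times $i\tau$ defines a map $P_q\to\Lambda$. Let $\Lambda_0$ be its compact image. A path in $P_q$ and the associated broken geodesic are at distance at most $2\tau V$ at all times. Hence the composition of $P_q\to\Lambda$ with the inclusion of $\Lambda$ into the path space is homotopic to the inclusion of $P_q$. By Lemma~\ref{l:paths}, the map $\Hom_*(\Lambda_0)\to\Hom_*(\Lambda)$ has rank at least $N$.

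On $\Lambda_0$ we have $|v_i|\le\tau V_0$ and $\sum_i|v_i|\le\ell+D$. By \eqref{e:approx} and Lemma~\ref{l:K}\,(iii), applied to the vectors $v_i/\tau$, we get $S_s\le R(\ell+D)+1$ over $\Lambda_0$. Since $G'(r)\to V>V_0$, we also have $S_s\to-\infty$ as $\max_i|p_i|\to\infty$, uniformly over $\Lambda_0$ and in $s$. Translate the trivialization so that $Z=\Lambda\times\{0\}$. For a large closed ball $B\subset\RR^{dm}$ and every $c>R(\ell+D)+1$ we then have inclusions
\[
(\Lambda_0\times B,\Lambda_0\times\pp B)\subset(\{S_s<c\},X^-)\subset(X,X\setminus Z).
\]
By the K\"unneth formula, their composition induces the map $\Hom_{*-dm}(\Lambda_0)\to\Hom_{*-dm}(\Lambda)$. Hence $\nu_s(c)\ge N$.

(ii) The derivative $\pp_sW_s$ is bounded, so $\sup_X|S_s-S_{s'}|\le C|s-s'|$. Since $X^-$ and $Z$ do not depend on $s$, it follows that $|c_j(s)-c_j(s')|\le C|s-s'|$.

(iii) Suppose that $n$ of the numbers $c_j(s)$ are equal to $c$. Then $\nu_s(c+\eps)\ge\nu_s(c-\eps)+n$ for small $\eps>0$. The exact sequence of the triple $(\{S_s<c+\eps\},\{S_s<c-\eps\},X^-)$ shows that
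\[
\dim\Hom_*\bigl(\{S_s<c+\eps\},\{S_s<c-\eps\}\bigr)\ge n .
\]
By Lemma~\ref{l:morse} and Morse theory \cite{Pal}, for small $\eps$ the left hand side is the number of chords of action $c$.
\end{proof}

\subsection{Differentiating the average}

\begin{proposition}\label{p:key}
Assume that $(s,q)$ is regular for almost every $s\in I$. Let $J_1,\dots,J_r$ be a partition of $I$ into intervals, and let $T_1,\dots,T_r\in(0,L)$. Then
\[
\sum_{i=1}^rT_i\Bigl(|J_i|-\frac1N\int_{J_i}n_{T_i}(s,q)\,ds\Bigr)\le R(\ell+D)+2 .
\]
\end{proposition}

\begin{proof}
The function $F=c_1+\dots+c_N$ is Lipschitz. For almost every $s_0$ in the interior of $I$, the pair $(s_0,q)$ is regular and $F'(s_0)$ exists. Fix such an $s_0$, and let $x_\alpha(s)$ be the families given by Lemma~\ref{l:branches} for $B=R(\ell+D)+1$.

Choose $s_n\to s_0$ with $s_n\ne s_0$ and $(s_n,q)$ regular. By Proposition~\ref{p:minimax}, for large $n$ there is a set $A$ of $N$ indices with
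\[
F(s_n)=\sum_{\alpha\in A}\ca_{s_n}(x_\alpha(s_n)).
\]
After passing to a subsequence, $A$ does not depend on $n$. By continuity the identity also holds at $s_0$. Taking difference quotients gives
\[
F'(s_0)=\sum_{\alpha\in A}T(x_\alpha(s_0)).
\]
These $N$ chords are distinct and have nonnegative durations. At most $n_T(s_0,q)$ of them have duration $\le T$. Therefore $F'(s_0)\ge T\bigl(N-n_T(s_0,q)\bigr)$ for every $T\in(0,L)$. We use this with $T=T_i$ on $J_i$ and integrate. By Proposition~\ref{p:minimax}\,(i), $\int_IF'\le N(R(\ell+D)+2)$, and the claim follows.
\end{proof}

\section{Proof of Theorem 1}\label{s:th1}

Divide $I$ into intervals $J_i=[s_{i-1},s_i]$, $i=1,\dots,r$, of length at most $\delta$, and put
\[
\kappa_i=\delta+\max\{h(E)\mid s_{i-1}-\delta\le E\le s_i+2\delta\}.
\]
These data do not depend on $\ell$. Fix $\gamma'\in(0,\gamma)$ and put $T_i=\gamma'\ell/\kappa_i$. By \eqref{e:LV}, $T_i\le\gamma\ell/\delta<L$. Proposition~\ref{p:count} shows that the mean value over $q\in M$ of
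\[
\sum_{i=1}^r\int_{J_i}n_{T_i}(s,q)\,ds
\]
is at most $C\ell e^{\gamma'\ell}$ for large $\ell$, with $C$ independent of $\ell$. Hence we can choose $q$, depending on $\ell$, such that this sum is at most $2C\ell e^{\gamma'\ell}$ and $(s,q)$ is regular for almost every $s$. Since $N\ge e^{\gamma\ell}$, Proposition~\ref{p:key} gives
\[
\gamma'\ell\sum_{i=1}^r\frac{|J_i|}{\kappa_i}\,\le\,R(\ell+D)+2+\frac{2C\gamma}{\delta}\,\ell^2e^{(\gamma'-\gamma)\ell}.
\]
Dividing by $\ell$ and letting $\ell\to\infty$, we obtain $\sum_i|J_i|/\kappa_i\le R/\gamma'$.

Let $h_\delta(E)=\delta+\max\{h(E')\mid|E'-E|\le3\delta\}$. Then $h_\delta\ge\kappa_i$ on $J_i$, and so
\[
\int_a^{b-2\delta}\frac{dE}{h_\delta(E)}\le\frac R{\gamma'} .
\]
By Lemma~\ref{l:usc}, $h_\delta$ decreases to $h$ as $\delta$ decreases to $0$. Monotone convergence yields $\int_a^bdE/h(E)\le R/\gamma'$. Since $\gamma'$ can be taken arbitrarily close to $C(M,g)$, inequality \eqref{e:main} follows.

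Finally, let $c_u(H)<a<b$ be arbitrary. By the definition of $c_u(H)$ there is $u$ with $H\le a$ on the graph of $du$, and we can take $R=2R_1$. So $1/h$ is integrable on $[a,b]$. In particular, $h>0$ almost everywhere on $(c_u(H),\infty)$. \qed

\section{Proof of Corollaries 1 and 2}\label{s:cor}

Let $U$ and $\Sigma$ be as in Corollary 1, and let $\psi_s$ be as in the definition of stability. After replacing $s$ by $-s$ on some components of $\Sigma$, we may assume that $\psi_s(\Sigma)$ lies outside $U$ for $s>0$. Choose $H$ tending to $+\infty$ such that $U=\{H\le0\}$ and $\Sigma_s=\psi_s(\Sigma)$ is a regular level for $|s|\le\frac12$. The hypothesis on $U$ gives $c_u(H)\le0$. By Theorem 1, $h(s)>0$ for some $s\in(0,\frac12)$. The map $\psi_s$ conjugates a time change of the flow on $\Sigma$ to the flow on $\Sigma_s$. These flows have no fixed points, so $h(0)>0$. This proves Corollary 1.

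A closed surface of negative Euler characteristic has a fundamental group of exponential growth, and so it is energy hyperbolic. By Sard's theorem and Theorem 1, for almost every $E>c_u(H)$ the level $\Sigma_E$ is a closed $3$-manifold on which the flow has no fixed points and has positive entropy. By Corollary 1, the same is true of the hypersurfaces considered there. For such a flow, the number of geometrically distinct closed orbits of period at most $T$ grows exponentially, by Katok \cite{Ka} and Lima--Sarig \cite[Theorem 1.1]{LiS}. This proves Corollary 2. \qed

\section{Proof of Theorem 2 and Corollary 3}\label{s:th2}

We may assume that $\FF$ is a prime field, and we use it as coefficients. Put $\Gamma=\pi_1(M)$. Let $\Omega_0\subset\Omega$ be the component of contractible loops, which we identify with the loop space of $\Mt$. The group $\Gamma$ lies in degree $0$ of the Pontryagin algebra $\Hom_*(\Omega)$. It acts by conjugation on the connected Hopf algebra $A=\Hom_*(\Omega_0)$. Let $n\ge1$ be minimal such that $\Hom_{n+1}(\Mt)$ is infinite dimensional.

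\subsection{A primitive class with independent conjugates}

\begin{lemma}\label{l:orbit}
There are $t\in\Gamma$ and a primitive class $x\in A_n$ such that the classes $x_i=t^ixt^{-i}$, $i\in\mathbb Z$, are primitive and linearly independent.
\end{lemma}

\begin{proof}
By Gromov's theorem \cite{Gr}, $\Gamma$ is virtually nilpotent, and hence virtually polycyclic. So $\Gamma$ is a product $\langle t_1\rangle\cdots\langle t_r\rangle$ of finitely many cyclic subgroups, and $\FF[\Gamma]$ is Noetherian \cite{Ha}. Since $M$ is closed, $\Hom_{n+1}(\Mt)$ is then a finitely generated $\FF[\Gamma]$-module. If all orbits of each $\langle t_j\rangle$ spanned finite dimensional subspaces, the same would hold for $\Gamma$, and the module would be finite dimensional. Hence there are $t\in\Gamma$ and $y\in\Hom_{n+1}(\Mt)$ such that $\FF[t,t^{-1}]\,y$ is infinite dimensional. This cyclic module is therefore free over the ring of Laurent polynomials.

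Consider the Serre spectral sequence of the path fibration of $\Mt$. It has $E^2_{i,j}=\Hom_i(\Mt)\otimes A_j$ and converges to the homology of a point. For $0<j<n$, the space $A_j$ is killed by differentials from subquotients of $\Hom_i(\Mt)\otimes A_{j-i+1}$ with $2\le i\le n$. By induction, $A_j$ is finite dimensional for $j<n$. It follows that the differentials $d^2,\dots,d^n$ leaving the position $(n+1,0)$ have finite dimensional targets. So $E^{n+1}_{n+1,0}$ has finite codimension in $\Hom_{n+1}(\Mt)$. This subspace is the image of the homology suspension $e\colon A_n\to\Hom_{n+1}(\Mt)$.

The primitive classes in $A_n$ form the kernel of the reduced coproduct, whose target $\bigoplus_{0<j<n}A_j\otimes A_{n-j}$ is finite dimensional. Hence their image under $e$ also has finite codimension. We can thus choose a primitive class $x\in A_n$ such that $e(x)$ is a nonzero element of $\FF[t,t^{-1}]\,y$.

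The map $e$ is induced by the evaluation map $S^1\times\Omega_0\to\Mt$. Up to free homotopy, this map takes conjugation by $t$ to the deck transformation $t$. So the classes $e(x_i)=t^ie(x)$ are linearly independent, and hence so are the $x_i$. They are primitive because conjugation is induced by a continuous self-map of $\Omega_0$.
\end{proof}

\subsection{Exponentially many short products}

Fix $m\in\mathbb N$. For each subset $\{i_1<\dots<i_r\}$ of $\{1,\dots,m\}$ consider the product $x_{i_1}\cdots x_{i_r}\in A_{rn}$. The component in $A_n^{\otimes r}$ of its iterated coproduct is
\[
\sum_{\sigma\in S_r}\pm\,x_{i_{\sigma(1)}}\otimes\dots\otimes x_{i_{\sigma(r)}} .
\]
These tensors are nonzero in every characteristic, and different subsets involve disjoint sets of basis tensors. So the $2^m$ products are linearly independent.

As in the lamplighter group, the conjugating elements telescope:
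\[
x_{i_1}\cdots x_{i_r}=t^{i_1}\,x\,t^{i_2-i_1}\,x\cdots t^{i_r-i_{r-1}}\,x\,t^{-i_r}.
\]
The right hand side is a word of at most $3m$ letters $t$, $t^{-1}$, $x$. Choose $\ell_0$ such that these three classes come from $\ce^{\ell_0^2/2}$. A concatenation of $j$ loops in $\ce^{\ell_0^2/2}$, each traversed in time $1/j$, lies in $\ce^{(j\ell_0)^2/2}$. Therefore $\beta_\FF(3m\ell_0)\ge2^m$ for all $m$. Since $\beta_\FF$ is monotone, $C(M,g)\ge(\log2)/(3\ell_0)>0$. This proves Theorem 2. \qed

\subsection{Proof of Corollary 3}

By Example 1 and Theorem 2, we may assume that $\Gamma$ has polynomial growth and that $\Hom_*(\Mt;\QQ)$ is finite dimensional.

In case (i) we argue as in \cite{PP}. There are a finite simply connected complex $K$ and a rational homotopy equivalence $K\to\Mt$, see \cite[\S9]{FHT}. It induces an isomorphism on rational loop space homology. Since $K$ is not elliptic, this homology grows exponentially \cite[\S33]{FHT}. So Example 2 applies.

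Case (ii) cannot occur under our assumptions. Indeed, a finite cover $M'$ of $M$ has an infinite torsion free nilpotent fundamental group. Its classifying space is a closed nilmanifold $Q$ of positive dimension, so $\chi(Q)=0$. The spectral sequence of the homotopy fibration $\Mt\to M'\to Q$ gives $\chi(M')=\chi(\Mt)\chi(Q)=0$. \qed

\section{An example}\label{s:example}

We prove Theorem 3. Left-invariant flows on $\mathbf{Sol}$ were studied in \cite{BT,BP} and \cite[Section 7]{MS}. We choose one whose energy levels become tangent to the axis that carries the entropy.

The group $\mathbf{Sol}$ is $\RR^3$ with the product
\[
(x,y,z)\star(x',y',z')=(x+e^zx',\,y+e^{-z}y',\,z+z').
\]
Let $M$ be its left quotient by a cocompact lattice. Such a lattice has exponential growth, so $M$ is energy hyperbolic. The left-invariant frame $e_1=e^z\pp_x$, $e_2=e^{-z}\pp_y$, $e_3=\pp_z$ defines momenta $\mu_i=\langle p,e_i\rangle$ and identifies $T^*M$ with $M\times\RR^3$.

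Let $\cc\subset[1,2]$ be a Cantor set. Choose an even function $f\colon\RR\to\RR$ with $f(0)=0$ and $f(t)\to\infty$ as $t\to\infty$, such that on $(0,\infty)$ the derivative $f'$ is nonnegative and vanishes exactly on $\cc$. Then $f$ is strictly increasing on $[0,\infty)$. Choose a function $w$ with compact support in $\RR\setminus\{0\}$ such that $w(t)=1/t$ near $\pm\cc$. Define
\[
H=\tfrac12(\mu_1^2+\mu_2^2)+f(\mu_3)+\eps\,\mu_1w(\mu_3).
\]
This function tends to $+\infty$ at infinity. We write $\pp_iH$ for $\pp H/\pp\mu_i$.

The function $\omega(t)=(tw(t))'$ has compact support disjoint from $\pm\cc\cup\{0\}$. So we can fix $\eps>0$ such that $\eps^2\omega(t)^2\le tf'(t)$ for all $t$. The radial derivative of $H$ then satisfies
\[
\sum_i\mu_i\pp_iH=\mu_1^2+\mu_2^2+\mu_3f'(\mu_3)+\eps\mu_1\omega(\mu_3)\,\ge\,\tfrac12\bigl(\mu_1^2+\mu_2^2+\mu_3f'(\mu_3)\bigr).
\]
Apart from the origin, it vanishes only at the points $(0,0,t)$ with $t\in\pm\cc$. At these points $\pp_1H=\eps/t\ne0$. Since $\cc$ contains no interval, assertion (i) of Theorem 3 follows. We also see that $\Sigma_E$ is fiberwise starshaped for every $E>0$ outside the Cantor set $f(\cc)$.

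\begin{proposition}\label{p:sol}
$h(f(t_0))\le f'(t_0)$ for all $t_0>0$.
\end{proposition}

\begin{proof}
The level in question is $M\times S$ for a closed surface $S\subset\RR^3$. Hamilton's equations are $\dot q=\sum_i(\pp_iH)\,e_i$ and
\[
\dot\mu_1=\mu_1\pp_3H,\qquad\dot\mu_2=-\mu_2\pp_3H,\qquad\dot\mu_3=\mu_2\pp_2H-\mu_1\pp_1H .
\]
The last three equations define a divergence free vector field on $\RR^3$ that preserves $H$. Its flow on $S$ therefore preserves an area density. Let $\nu$ be an ergodic invariant probability measure on $M\times S$, let $\bar\nu$ be its projection to $S$, and put $\alpha=\int\pp_3H\,d\nu$. We write $\zeta(t)$ for the integral of $\pp_3H$ along an orbit from time $0$ to time $t$. By the ergodic theorem, $\zeta(t)/t\to\alpha$ almost everywhere.

We first show that $h_\nu\le|\alpha|$. The flow maps each fiber $M\times\{\mu\}$ to another one by a right translation, whose $z$-component is $\zeta(t)$. In the frame $e_1,e_2,e_3$, the differential of this translation is triangular with diagonal entries $e^{-\zeta(t)},e^{\zeta(t)},1$. So the Lyapunov exponents along the fibers are $-\alpha,\alpha,0$. If $\bar\nu$ is a Dirac mass, then $\nu$ is supported on one invariant fiber, and Ruelle's inequality on this fiber gives $h_\nu\le|\alpha|$. Otherwise, by ergodicity, $\bar\nu$-almost no point is a rest point. One exponent of the flow on $S$ then vanishes, namely the one in the flow direction, and the other vanishes because area is preserved. Ruelle's inequality on $M\times S$ again gives $h_\nu\le|\alpha|$.

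The surface $S$ meets the $\mu_3$-axis exactly in the two rest points $(0,0,\pm t_0)$. If $\bar\nu$ is the Dirac mass at one of them, then $|\alpha|=f'(t_0)$. Otherwise $(\mu_1,\mu_2)\ne(0,0)$ almost everywhere. We have $\mu_1(t)=e^{\zeta(t)}\mu_1(0)$ and $\mu_2(t)=e^{-\zeta(t)}\mu_2(0)$. By Poincar\'e recurrence, along almost every orbit $\zeta(t_j)\to0$ for some sequence $t_j\to\infty$. Hence $\alpha=0$. The variational principle completes the proof.
\end{proof}

By Proposition~\ref{p:sol}, $h$ vanishes on $f(\cc)$. This proves (ii). Finally, let $t_1=\max\cc$. Since $t_1$ is an accumulation point of zeros of $f'$, the function $f'$ vanishes to infinite order at $t_1$. For $r>1$ we conclude that
\[
\int_{f(t_1)}^{f(t_1+1)}h(E)^{-r}\,dE\,\ge\int_{t_1}^{t_1+1}f'(t)^{1-r}\,dt=\infty .
\]
This proves (iii). \qed

\end{document}
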